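\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bu}{\mathbf u}
\newcommand{\st}{\mathrm{st}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title[Water wave breathers]{Breathers for capillary-gravity water waves with localized vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

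\begin{document}

\begin{abstract}
We prove that the two-dimensional water wave problem over a flat bed has breathers: exact, unforced, unsteady solutions that are periodic in time and exponentially localized in space. They exist for all positive values of gravity, surface tension, depth and period. The free surface is real analytic. The vorticity is a finite measure with compact support, made of countably many point vortices with one accumulation point. These waves are abundant: after rescaling, their oscillating parts approximate every reversible periodic surface motion with zero time mean.

A breather must avoid radiating at each of its infinitely many harmonics. We meet all of these conditions at once by placing weak vortices in resonant orbits, and we work in spaces of analytic functions in which the time-periodic problem loses no derivatives.
\end{abstract}
\maketitle

\section{Introduction}

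Let an ideal fluid of unit density occupy the layer
\[
\Omega(t)=\{(x_1,x_2)\in\R^2: -h<x_2<\eta(x_1,t)\}.
\]
With gravity $g>0$ and surface tension $\sigma>0$, its velocity $v$ and pressure $p$ satisfy
\begin{equation}\label{euler}
\begin{aligned}
&\p_tv+(v\cdot\nabla)v+\nabla p+ge_2=0,\quad \nabla\cdot v=0 &&\text{in }\Omega(t),\\
&v_2=0&&\text{on }x_2=-h,\\
&\eta_t=v_2-v_1\eta_{x_1},\quad p=-\sigma\eta_{x_1x_1}(1+\eta_{x_1}^2)^{-3/2}&&\text{on }x_2=\eta .
\end{aligned}
\end{equation}
A basic question is which localized disturbances of still water persist for all time. The classical examples are solitary traveling waves. Ehrnstr\"om, Walsh and Zeng \cite{EWZ} showed that smooth localized vorticity can also hold a disturbance at rest. In both cases the surface has a fixed shape.

The next possibility is a \emph{breather}, a localized solution whose surface changes periodically in time. There is a strong reason to doubt that breathers exist. Every nonzero multiple of the basic frequency is the frequency of a propagating linear wave, and the nonlinearity is expected to excite all of these harmonics. Any one of them can carry energy to infinity. The purpose of this paper is to show that submerged vorticity, moving freely with the flow, can suppress this radiation exactly.

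\subsection{Main theorem}
Write $z=x_1+ix_2$. By a \emph{wave with point vortices} we mean a flow of the form
\begin{equation}\label{U}
U:=v_1-iv_2=\sum_a\frac{\Gamma_a}{i(z-z_a(t))}+U_{\rm reg}(z,t),\qquad \sum_a|\Gamma_a|<\infty ,
\end{equation}
where $U_{\rm reg}$ is holomorphic in $\Omega(t)$ and the strengths $\Gamma_a$ are real constants. The vorticity is thus $2\pi\sum\Gamma_a\delta_{z_a}$. The points $z_a(t)$ must be distinct, have uniformly bounded speeds, and remain in a fixed compact subset of the water. We require that \eqref{euler} hold classically off the closure of $\{z_a(t)\}$, and that
\begin{equation}\label{HK}
\overline{\dot z_a}=\sum_{b\ne a}\frac{\Gamma_b}{i(z_a-z_b)}+U_{\rm reg}(z_a),\qquad
\sup_t\sum_{a\ne b}\frac{|\Gamma_a\Gamma_b|}{|z_a-z_b|}<\infty .
\end{equation}
The first condition is the Helmholtz--Kirchhoff law. The second allows the interaction to be symmetrized in $a$ and $b$. The vorticity equation then holds in the weak form of \cite{Sch} throughout the fluid, so no external force is hidden at an accumulation point of the vortices.

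\begin{theorem}\label{main}
Let $g,\sigma,h,T>0$, let $m\ge2$ be an integer, and put $Y=C^m(\R/T\Z;H^m(\R))$. Suppose that $\eta_*\in Y$ is real and satisfies
\[
\eta_*(-x_1,-t)=\eta_*(x_1,t),\qquad \int_0^T\eta_*(\cdot,t)\,dt=0 .
\]
For every $\iota>0$ there are $\ep_0,\mu_0>0$, a time-independent function $\eta_0<0$, and $\eta_1\in Y$ with $|\eta_1-\eta_*|_Y<\iota$, such that the following holds. For each $\ep\in(0,\ep_0)$ there is a wave with point vortices for which $\eta$ and $v$ are $T$-periodic in time and
\begin{equation}\label{asym}
\eta=\ep^4\eta_0+\ep^5\eta_1+O(\ep^{11/2})\quad\text{in }Y,\qquad \sum_a|\Gamma_a|=O(\ep^2).
\end{equation}
The surface is real analytic in $x_1$, the vortices have one accumulation point at each time, and
\[
|\eta|+|v|\le Ce^{-\mu_0|x_1|}\qquad\text{for }|x_1|\ge h .
\]
\end{theorem}

Take $\eta_*$ with a nonzero first harmonic and take $\iota$ small. For small $\ep$ the surface then has minimal period $T$. Since it is localized, it is not steady in any frame. Hence \emph{breathers exist for every $g,\sigma,h,T>0$}. They have no oscillatory tails, and no values of the parameters are excluded.

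The theorem has three limitations. The construction uses infinitely many vortices. As in every point vortex model, the kinetic energy diverges logarithmically at the vortices, and we do not obtain smooth vorticity. Finally, the proof needs $\sigma>0$.

\subsection{History and relation to earlier work}
Traveling capillary-gravity waves with a point vortex or a vortex patch were constructed by Shatah, Walsh and Zeng \cite{SWZ}. Varholm \cite{V} treated several point vortices in finite depth, and large-amplitude gravity waves with a vortex were found in \cite{CVWW}. The stationary vortex spikes of \cite{EWZ} have recently been extended to multiple spikes \cite{FWZ} and continued globally \cite{XZZ}. All of these waves are steady. For unsteady motion with point vortices there are results on long-time existence \cite{Su} and on stability \cite{SWZh}.

Time-periodic standing waves were obtained by Nash--Moser methods in \cite{PT,IPT,AB}. They are periodic in space. For small localized irrotational waves, the local energy decay estimates of Alazard, Ifrim and Tataru \cite{AIT1,AIT2} leave no room for breathers in the regimes where they apply. Long-lived breather-like wave groups have been observed numerically \cite{DZ}, and modulating pulses with small tails are known for quasilinear model equations \cite{GS}. We know of no earlier construction of an exact breather for \eqref{euler}, with or without point vortices.

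Experience with semilinear wave equations suggests that breathers in a homogeneous medium are exceptional \cite{SK,De,BMW,GGSZ}. They can be produced by designing the coefficients of the equation \cite{BCLS}. In \eqref{euler} there are no coefficients to design, and the mechanism that stops the radiation has to be part of the solution.

Several ingredients of the proof have a history. The conformal formulation is classical; see \cite{DKSZ,EWZ}. Sources whose waves cancel at one frequency underlie McIver's linear trapped modes \cite{M}, and a similar cancellation for steady flow past two fixed vortices is studied in \cite{ST}. Our function spaces rest on the idea of complex scaling \cite{AC}. The link between vortex equilibria and rational functions without residues is well known \cite{ANSTV,KWCC}. The use of reversibility to continue circular orbits goes back to Poincar\'e.

\subsection{Heuristic discussion}
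Take $T=2\pi$. The $n$th harmonic radiates at the wavenumber $k_n>0$ defined by
\begin{equation}\label{disp}
k_n(g+\sigma k_n^2)\tanh(hk_n)=n^2,\qquad k_n\sim(n^2/\sigma)^{1/3}.
\end{equation}
For reversible solutions, the absence of radiation is one real condition for each $n\in\Z\setminus\{0\}$.

\emph{Antennas.} Two weak vortices on opposite sides of a stronger one, circling it with angular velocity $n/2$, produce a quadrupole of frequency $n$. Its amplitude is proportional to their strength, which we may choose. We use these amplitudes to cancel the radiation. An antenna is efficient only if it lies within about one wavelength of the uppermost singularity of the flow. We therefore let the antennas accumulate at a point $z_*$ from below, at distances comparable to $1/k_n$.

\emph{Holding the antennas in place.} Each antenna is paired with a vortex of opposite sign, so that the pair hovers in the ambient current. This current comes from a finite vortex equilibrium, the \emph{core}, which has a stagnation point of high order at $z_*$. Further antennas keep the order of this stagnation point high at all times. All unwanted interactions are then small by a large power of $n$.

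\emph{Regularity.} The surface equations are quasilinear, and dividing by their symbol normally loses derivatives near $k=k_n$. We use functions whose Fourier transforms are holomorphic in a sector. If such a function vanishes at $k_n$, then division by $k-k_n$ gains a full factor of $k_n$. The contraction principle therefore suffices.

\subsection{Plan}
Section \ref{s2} transfers the problem to a strip, and Section \ref{s3} constructs the core. In Section \ref{s4} we choose the antennas and solve the linearized problem. Section \ref{s5} contains the ansatz and the nonlinear estimates. The theorem is proved in Section \ref{s6}.

\subsection*{Notation}
Rescaling time changes only $g$ and $\sigma$, so we take $T=2\pi$. We fix the integers
\[
J=60,\qquad S\ge\max(200,m+2).
\]
We write $u=\sum u_ne^{int}$, $\hat u(k)=\int e^{-ik\alpha}u\,d\alpha$ and $\jb k=1+|k|$. The time mean of $u$ is $[u]$, and its oscillating part is $u^\circ=u-[u]$. A function of $(\alpha,t)$ is \emph{even} or \emph{odd} according to its parity under $(\alpha,t)\mapsto(-\alpha,-t)$. Constants implicit in $\lesssim$, $\eqsim$ and $O(\cdot)$ do not depend on $\ep$, on the harmonic or on the vortex considered.

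\section{Reformulation}\label{s2}

\subsection{The surface equations}
A depth $d\in(0,h/2)$ will be fixed in Section \ref{s3}. For a smooth, decaying, real function $u$, let $\cE u$ be the holomorphic function on the strip $-h<\im w<0$ with imaginary part $u$ on the top and $0$ on the bottom, normalized by $\re\cE u(-id)=0$. Explicitly,
\begin{equation}\label{ext}
(\cE u)'(w)=\frac1{2\pi}\int_\R\frac{ke^{-hk}}{\sinh hk}\,e^{ikw}\hat u(k)\,dk .
\end{equation}
At $w=\alpha\in\R$ this equals $\Lambda u+iu_\alpha$, where $\Lambda$ has symbol $k\coth hk$.

We parametrize the fluid by $Z=w+\cE y$, with $y(\alpha,t)$ small. On the top, $Z=\alpha+X+iy$ and $X_\alpha=\Lambda y$. With $z_a=Z(w_a)$, define $U$ by $U\circ Z=W/Z'$, where
\[
W=(\cE\psi)'+\frac{\pi}{2ih}\sum_a\Gamma_a\Big(\coth\frac{\pi(w-w_a)}{2h}-\coth\frac{\pi(w-\bar w_a)}{2h}\Big).
\]
The vortex part of $W$ is real on both edges of the strip. So $U$ has the form \eqref{U} and satisfies the condition on the bed. Write $w_a=-id-i\theta_a$. On the top we have $W=\Lambda\psi+\vartheta+i\psi_\alpha$, with
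\begin{equation}\label{theta}
\begin{gathered}
\vartheta=\sum_a\Gamma_a\big(P(\alpha,\theta_a)+P(-\alpha,\bar\theta_a)\big),\\
P(\alpha,\theta)=\frac{\pi}{2ih}\Big(\coth\frac{\pi(\alpha+id+i\theta)}{2h}-\tanh\frac{\pi\alpha}{2h}\Big).
\end{gathered}
\end{equation}

Away from the vortices the flow has a local potential. Its time derivative is single valued, because the $\Gamma_a$ are constant. The Euler equations hold there with the pressure given by Bernoulli's law, up to a function of time. The kinematic condition, and the $\alpha$-derivative of the dynamic condition, read
\begin{equation}\label{surf}
\begin{aligned}
y_t+\psi_\alpha&=y_\alpha X_t-y_tX_\alpha,\\
\Lambda\psi_t+(g-\sigma\p_\alpha^2)y_\alpha+\vartheta_t&=-\mathcal N_\alpha ,
\end{aligned}
\end{equation}
where
\[
\mathcal N=\frac{|W|^2}{2|Z'|^2}-\re\frac{WZ_t}{Z'}+\sigma\Big(y_{\alpha\alpha}-\frac{\im(Z''\overline{Z'})}{|Z'|^3}\Big).
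\]
The free function of time in the pressure recovers the dynamic condition from its derivative. Since $y_\alpha X_t-y_tX_\alpha=(yX_t)_\alpha-(yX_\alpha)_t$, the time mean of \eqref{surf} follows from
\begin{equation}\label{mean}
[\psi]=[yX_t],\qquad (g-\sigma\p_\alpha^2)[y]=-[\mathcal N].
\end{equation}

\subsection{The vortex equations}
Put $z_*=Z(-id,t)$ and $\zeta=i(z-z_*)$, so that positive $\zeta$ lies directly below $z_*$. All vortices will lie in $|\zeta|<d/4$. Let $\Theta$ be the inverse of $\theta\mapsto i(Z(-id-i\theta)-z_*)$, so that $\theta_a=\Theta(\zeta_a)$. The velocity relative to $z_*$ is described by
\[
V(\zeta):=U-\overline{\dot z_*}=\sum_a\frac{\Gamma_a}{\zeta-\zeta_a}+H(\zeta),
\]
where
\begin{equation}\label{H}
\begin{aligned}
H(\zeta)&=\sum_a\Gamma_a\big(K(\zeta,\zeta_a)+K^*(\zeta,\bar\zeta_a)\big)
+\Theta'(\zeta)(\cE\psi)'(-id-i\Theta(\zeta))+\cE y_t(-id),\\
K(\zeta,z)&=\frac{\pi\Theta'(\zeta)}{2h}\cot\frac{\pi(\Theta(\zeta)-\Theta(z))}{2h}-\frac1{\zeta-z},\\
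K^*(\zeta,\bar z)&=-\frac{\pi\Theta'(\zeta)}{2h}\cot\frac{\pi(2d+\Theta(\zeta)+\overline{\Theta(z)})}{2h}.
\end{aligned}
\end{equation}
Both kernels are holomorphic when their two arguments have modulus less than $d/2$. We write $K_0,K_0^*$ for the kernels with $\Theta(\zeta)=\zeta$. The law of motion in \eqref{HK} becomes
\begin{equation}\label{HK2}
i\,\overline{\dot\zeta_a}=\sum_{b\ne a}\frac{\Gamma_b}{\zeta_a-\zeta_b}+H(\zeta_a).
\end{equation}
We shall also impose $\mathcal T\equiv0$, where $\mathcal T$ is the formal Taylor polynomial of $V$:
\begin{equation}\label{T}
\mathcal T(\zeta)=\sum_{l=0}^{J-1}T_l\zeta^l,\qquad T_l=\frac{H^{(l)}(0)}{l!}-\sum_a\Gamma_a\zeta_a^{-l-1}.
\end{equation}

We look only for \emph{reversible} solutions. This means that $y$ and $\psi$ are even, and that the vortex configuration at time $-t$ is the complex conjugate, in $\zeta$, of that at time $t$. Then both sides of \eqref{surf} are odd, $V(\bar\zeta,-t)=\overline{V(\zeta,t)}$, and the $T_l$ have real Fourier coefficients.

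\section{An equilibrium with a degenerate stagnation point}\label{s3}

In this section $y=\psi=0$. Consider $N=2J+1$ vortices with strengths $\kappa_k=\kappa_{-k}$ at points $b_k=\bar b_{-k}$, $|k|\le J$. There are $3J+2$ real parameters. Let $E_k$ be the right side of \eqref{HK2} at $b_k$. The conditions $E_k=0$ and $T_l=0$ are $3J+1$ real equations.

\begin{lemma}\label{core}
For some $d\in(0,h/2)$ these equations have a solution at which their derivative is surjective, with $\re b_k>0$, $|b_k|<d/8$ and $V^{(J)}(0)\ne0$.
\end{lemma}

\begin{proof}
\emph{The whole plane.} First omit $H$. Set $u=\zeta/(2-\zeta)$ and
\[
V=\frac{\zeta^J(2-\zeta)^J}{\zeta^N-(2-\zeta)^N},\qquad R=\frac1{2N(1-u^N)},\qquad\text{so that }R_\zeta=V^2 .
\]
The poles of $V$ are $b_k=1+i\tan(\pi k/N)$. On the line $\re\zeta=1$ the numerator is positive and the denominator is imaginary, so the residues $\kappa_k$ are real and nonzero. Their sum is $(-1)^J/2$. The residue of $V^2$ at $b_k$ is $2\kappa_kE_k$, and it vanishes because $V^2$ is a derivative. Also $V$ has a zero of order exactly $J$ at $0$. We therefore have a solution.

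We claim that the kernel of the linearized equations has dimension at most two. Let $\dot V$ be the variation of $V$ along an element of the kernel. Then $V\dot V$ has no residues and $\dot V=O(\zeta^J)$. Hence $\dot R=\int_0^\zeta2V\dot V$ is rational. It has at most double poles at the $b_k$, is bounded at infinity, is $O(\zeta^N)$ at $0$, and equals a constant plus $O((\zeta-2)^{J+1})$ at $2$. Since $R_u=u^{N-1}/(2(1-u^N)^2)$, the quotient $f=\dot R/R_u$ is a real polynomial of the form
\[
f(u)=f_0\,u(1-u^N)+\sum_{r=1}^{J+1}f_ru^r .
\]
It determines the element of the kernel. The first term comes from scaling all strengths, so assume $f_0=0$.

The residue of $\dot R=f\zeta_uV^2$ at $b_k$ is $\kappa_k^2\big(f'-2f/(1+u)\big)$, evaluated at $u=e^{i\varphi}$, $\varphi=2\pi k/N$. This residue also equals $-2\kappa_k\dot\kappa_k$, so it is real. Taking imaginary parts and multiplying by $2\cos(\varphi/2)$ gives
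\[
\sum_{r=1}^{J+1}f_r\big(r\,s_{r-1}+(r-2)s_r\big)=0,\qquad s_r:=\Big(\sin\frac{(2r-1)\pi k}N\Big)_{k=1}^J .
\]
Here $s_{J+1}=0$, and $s_1,\dots,s_J$ is the discrete sine basis up to order and signs of the coordinates. The vectors multiplying $f_2,\dots,f_{J+1}$ are triangular in this basis, with nonzero diagonal. So $f_1$ determines the other coefficients, and the claim follows.

Because $\sum\kappa_kE_k\equiv0$, dropping the equation $E_0=0$ does not change the kernel. The remaining $3J$ equations therefore have rank $3J$. Their kernel contains the dilation $\dot b_k=b_k$, $\dot\kappa_k=0$.

\emph{The strip.} Place the vortices at $\varrho b_k$ and take $d=h/2-\varrho$. The functions $\varrho E_k$ and $\varrho^{l+1}T_l$ extend analytically to $\varrho=0$, where they reduce to the planar ones. The kernel $K_0$ is antisymmetric, and $K_0^*(\zeta,\bar z)=\frac\pi{2h}\tan\frac{\pi(\zeta+\bar z-2\varrho)}{2h}$. Therefore
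\[
\varrho^{-1}\sum_k\kappa_kE_k=\frac{\pi^2}{2h^2}\Big(\sum_k\kappa_k\Big)\sum_k\kappa_k(b_k-1)+O(\varrho^2).
\]
Use this expression in place of $E_0$. At $\varrho=0$ it vanishes on the planar solution, and its derivative along the dilation is nonzero. The full system thus has rank $3J+1$, and the implicit function theorem gives the lemma for small $\varrho>0$.
\end{proof}

We fix $d$ and this solution, which we call the \emph{core}. We also fix $\delta_*>0$ such that $R_0(\zeta):=\zeta^{-J}V(\zeta)$ is holomorphic and nonzero on $|\zeta|\le4\delta_*$. It is real for real $\zeta$.

\section{The linearized problem}\label{s4}

\subsection{Function spaces}
For $\beta,b>0$ let $\mathcal B_b=\{w:|\im w|<b+|\re w|\tan\beta\}$. This is the union of the lines $ib'+e^{i\varphi}\R$ with $|b'|<b$ and $|\varphi|<\beta$, which we call the \emph{lines of} $\mathcal B_b$. Put
\[
D_n(k)=n^2k\coth hk-k^2(g+\sigma k^2),\qquad \varpi_n(k)=\jb k+|n|^{2/3}.
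\]
We fix $\beta<\pi/16$ and $\mu<\pi/(4h)$ so small that three conditions hold. First, the core lies in the cone
\[
\mathcal C=\{\theta:0<|\theta|<d/2,\ |\arg\theta|<\pi/2-2\beta\}.
\]
Second, $g+\sigma k^2\ne0$ on $\overline{\mathcal B_\mu}$. Third,
\begin{equation}\label{symbol}
|D_n(k)|\gtrsim\jb k\,\varpi_n(k)^3\min\Big(1,\frac{|k-k_n|}{k_n},\frac{|k+k_n|}{k_n}\Big),\qquad k\in\mathcal B_\mu,\ n\in\Z\setminus\{0\}.
\end{equation}

To see that \eqref{symbol} can be arranged, write $D_n=(n^2-G)k\coth hk$ with $G=k(g+\sigma k^2)\tanh hk$. We have $|k\coth hk|\eqsim\jb k$, and by evenness we may take $\re k\ge0$. On the convex set $\{\re k>k_*,\ |\arg k|<\pi/8\}$, with $k_*$ large, both $G^{1/3}/k$ and $(G^{1/3})'$ are close to $\sigma^{1/3}$. Factoring $n^2-G$ as a difference of cubes gives \eqref{symbol} when $k$ and $k_n$ both lie in this set. The bound is immediate when one of $|k|,|n|$ is bounded and the other is large. There remain a compact set of $k$ and finitely many $n$. The only real zeros are the simple zeros $\pm k_n$, and decreasing $\beta$ and $\mu$ excludes all others.

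Let $\cH^s$, $s\ge0$, be the Banach space of holomorphic functions on $\mathcal B_d$ with finite norm
\[
|u|_s=\sup\big\{|e^{\mu'w}u|_{H^s(L)}:\ |\mu'|<\mu,\ L\text{ a line of }\mathcal B_d\big\}.
\]
It is an algebra for $s\ge1$, and $\cH^1\cH^0\subset\cH^0$. A function belongs to $\cH^s$ exactly when $\hat u$ extends holomorphically to $\mathcal B_\mu$ and the right side of
\begin{equation}\label{PW}
|u|_s^2\eqsim\sup_{L\text{ a line of }\mathcal B_\mu}\int_L\jb k^{2s}e^{2d|\re k|}|\hat u(k)|^2\,|dk|
\end{equation}
is finite. Indeed, the mean value inequality shows that $u\in\cH^0$ decays exponentially in $\mathcal B_{d'}$ for each $d'<d$. By Cauchy's theorem, the integrals of $e^{-ikw}u$ over the lines of $\mathcal B_d$ agree for small $k$, so together they continue $\hat u$ to $\mathcal B_\mu$. For $w=ib+e^{i\varphi}\tau$ and $k=i\mu'+e^{-i\varphi}\xi$, Plancherel's theorem in $(\tau,\xi)$ gives \eqref{PW}. The converse is the same argument with $d$ and $\mu$ exchanged.

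For a Banach space $E$, let $A^s(E)$ have the norm $\sum\jb n^s|u_n|_E$, and put $A^s=A^s(\mathbb C)$. Define $\cX^s$ by
\[
|u|_{\cX^s}=\sum_{n\in\Z}\jb n^{S-1}|u_n|_{s,n},\qquad |f|_{s,n}=|f|_s+|n|^{2s/3}|f|_0 .
\]
By \eqref{PW}, the maps $\p_\alpha,\Lambda:\cX^{s+1}\to\cX^s$ and $\p_t:\cX^{s+3/2}\to\cX^s$ are bounded. The spaces $\cX^1$ and $\cX^{3/2}$ are algebras and $A^S$-modules, and $A^S(\cH^{3/2})\subset\cX^{3/2}\subset A^S(\cH^0)$.

The function $X$ does not decay, but it has the form
\begin{equation}\label{X}
X=c_0(y)+c_1(y)\tanh(\pi\alpha/2h)+My ,
\end{equation}
where $c_0,c_1$ are bounded functionals on $\cH^0$ and $M$ is bounded on each $\cH^s$. To see this, take $c_1=\hat y(0)/2h$. The transform of $\Lambda y-c_1\p_\alpha\tanh(\pi\alpha/2h)$ then vanishes at $0$ and can be divided by $ik$. In particular, multiplication by $X_t$ on $\cX^1$ or $\cX^{3/2}$ has norm $\lesssim|y^\circ|_{\cX^3}$.

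For $\theta\in\mathcal C$, the pole $-id-i\theta$ of $P(\cdot,\theta)$ is at distance $\gtrsim|\theta|$ from $\mathcal B_d$, and the other poles are at distance $\gtrsim1$. Also $P$ decays like $e^{-\pi|\re\alpha|/h}$. Direct integration for $s=0,2$ and interpolation give
\begin{equation}\label{Pbound}
|P(\cdot,\theta)|_s\lesssim|\theta|^{-s-1/2},\qquad \theta\in\mathcal C,\quad 0\le s\le2 .
\end{equation}

\subsection{The radiation conditions}

\begin{lemma}\label{division}
Let $n\ne0$, $F_1\in\cH^{3/2}$, $F_2\in\cH^0$, and $\|F\|=|F_1|_{3/2,n}+|F_2|_0$. The function $M_n=-in\hat F_2+ik(g+\sigma k^2)\hat F_1$ satisfies
\begin{equation}\label{Mbound}
|M_n(\pm k_n)|\lesssim|n|k_n^{-1/2}e^{-dk_n}\|F\| .
\end{equation}
If $M_n(\pm k_n)=0$, then the system
\[
iny+\psi_\alpha=F_1,\qquad in\Lambda\psi+(g-\sigma\p_\alpha^2)y_\alpha=F_2
\]
has a unique solution in $\cH^3\times\cH^{5/2}$, and $|y|_{3,n}+|\Lambda\psi|_{3/2,n}\lesssim\|F\|$.
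\end{lemma}

\begin{proof}
Let $c=\frac14\sin\beta$. The disc $|k-k_n|<2ck_n$ is swept out by lines of $\mathcal B_\mu$ through the origin. In polar coordinates, \eqref{PW} shows that the area integral of $|e^{dk}\hat u|^2$ over this disc is $\lesssim k_n|u|_0^2$. The mean value inequality gives
\begin{equation}\label{point}
|e^{dk}\hat u(k)|\lesssim k_n^{-1/2}|u|_0\qquad\text{on }\Delta=\{|k-k_n|\le ck_n\}.
\end{equation}
The analogous bound holds on $-\Delta$. Since $k_n^3\eqsim n^2$, this proves \eqref{Mbound}.

The system is equivalent to
\begin{equation}\label{cramer}
D_n\hat\psi=M_n,\qquad D_n\hat y=ik\hat F_2-ink\coth(hk)\hat F_1 .
\end{equation}
At $k=\pm k_n$ the second right side equals $-kM_n/n$. So $\hat y$ and $\hat\psi$ are holomorphic in $\mathcal B_\mu$. Outside the interiors of $\pm\Delta$, \eqref{symbol} gives
\[
\varpi_n^3|\hat y|+\varpi_n^{3/2}\jb k|\hat\psi|\lesssim\varpi_n^{3/2}|\hat F_1|+|\hat F_2| .
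\]
By \eqref{point}, the functions $k_n^3e^{dk}\hat y$ and $k_n^{5/2}e^{dk}\hat\psi$ are $O(k_n^{-1/2}\|F\|)$ on $\p\Delta$, and hence on $\Delta$ by the maximum principle. Every line meets $\Delta$ in a segment of length $O(k_n)$. The same reasoning applies to $-\Delta$, and \eqref{PW} completes the proof.
\end{proof}

\subsection{Choice of the antennas}
An \emph{antenna} $j$ has a frequency $n_j\in\Z\setminus\{0\}$, a position $\delta_j\in(0,\delta_*)$ and a variable real amplitude $q_j$. We use families with a bounded number of antennas per frequency that satisfy
\begin{equation}\label{sep}
\delta_j\eqsim|n_j|^{-2/3},\qquad |\delta_j-\delta_k|\gtrsim|n_k|^{-2}\quad(j\ne k).
\end{equation}
For now an antenna is an ideal quadrupole, acting on a function $f$ by $\frac12q_je^{in_jt}f''(\delta_j)$. In view of \eqref{theta}, \eqref{H} and \eqref{T}, we define
\begin{align*}
\vartheta^{\lin}&=\tfrac12\sum_jq_j\big(e^{in_jt}P''(\alpha,\delta_j)+e^{-in_jt}P''(-\alpha,\delta_j)\big),\\
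H^{\lin}&=\tfrac12\sum_jq_j\big(e^{in_jt}K_0''(\zeta,\delta_j)+e^{-in_jt}(K_0^*)''(\zeta,\delta_j)\big)+(\cE\psi)'(-id-i\zeta)+\cE y_t(-id),\\
T_l^{\lin}&=-\binom{l+2}2\sum_jq_j\delta_j^{-l-3}e^{in_jt}+\frac1{l!}\p_\zeta^lH^{\lin}(0).
\end{align*}
Double primes act on the second argument. We call the two terms of $T_l^{\lin}$ its singular and regular parts. The linearized operator is
\[
\cL(y,\psi,q)=\Big(y_t+\psi_\alpha,\ \ \Lambda\psi_t+(g-\sigma\p_\alpha^2)y_\alpha+\vartheta^{\lin}_t,\ \ (T_l^{\lin})_{l<J}\Big).
\]
Its domain consists of real, even $y,\psi$ with zero time mean and real sequences $q$, with norm
\[
|y|_{\cX^3}+|\Lambda\psi|_{\cX^{3/2}}+|q|,\qquad |q|:=\sum_j|n_j|^{S+5/3}|q_j| .
\]
Its target is the subspace of
\[
\cX^{3/2}\times\cX^0\times\prod_{l<J}A^{S_l},\qquad S_l=S-\tfrac{2l+1}3\ge S-40,
\]
in which all time means vanish, the first two components are real and odd, and the others have real Fourier coefficients. By \eqref{Pbound} and Cauchy's estimate, $|P''(\cdot,\delta_j)|_s\lesssim\delta_j^{-s-5/2}$. Hence $|\vartheta^{\lin}|_{\cX^{3/2}}\lesssim|q|$, and it follows that $\cL$ is bounded.

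\begin{proposition}\label{linear}
Given $\eta_*$ and $\iota$ as in Theorem \ref{main}, the antennas can be chosen so that $\cL$ has a bounded right inverse and $\ker\cL$ contains an element $(\eta_1,\psi_1,q^1)$ with $|\eta_1-\eta_*|_Y<\iota$.
\end{proposition}

\begin{proof}
Taking a Fej\'er mean, we may assume that $\eta_*$ has finitely many harmonics. The operator $\cL$ is an $\ell^1$ sum of blocks, one for each pair of harmonics $\pm n$, $n\ge1$. Summing the residues of $P''$ gives
\begin{equation}\label{An}
\widehat{\vartheta^{\lin}_n}=-\frac{\pi k^2\mathcal A_n(k)}{2\sinh hk},\qquad
\mathcal A_n(k)=\sum_{n_j=n}q_je^{k(h-d-\delta_j)}-\sum_{n_j=-n}q_je^{-k(h-d-\delta_j)} .
\end{equation}
By Lemma \ref{division}, the two surface equations with data $F$ are solvable provided that
\begin{equation}\label{rad}
n^2\widehat{\vartheta^{\lin}_n}(\pm k_n)=M_n(\pm k_n),
\end{equation}
where $M_n$ is formed from the $n$th harmonic of $F$. By parity these are two real conditions. The harmonic $-n$ is obtained by conjugation.

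\emph{High harmonics.} Fix an integer $L>2J+2$. For $n\ge n_0$ and $1\le r\le J+1$, put an antenna of frequency $n$ at $(Lrn+r)^{-2/3}$ and one of frequency $-n$ at $(Lrn+r+J+1)^{-2/3}$. The integers in parentheses are all distinct, as one sees by reducing modulo $L$. So \eqref{sep} holds. For both signs, $k_n\delta_j\to Y_r=(\sigma L^2r^2)^{-1/3}$.

Use the variables $a_j=nk_n^{5/2}q_j$. Multiply \eqref{rad} by $n^{-1}k_n^{1/2}e^{dk_n}$, and multiply the harmonics $\pm n$ of $T_l^{\lin}$ by $nk_n^{-l-1/2}$. Up to the common factor $n^{S-1}$, the weights on $q_j$ and $T_l^{\lin}$ are those of our norms. By \eqref{Mbound}, the right sides of \eqref{rad} become $O(\|F\|)$. As $n\to\infty$, the left sides of \eqref{rad} and the singular parts of $T_l^{\lin}$ converge, up to fixed nonzero factors, to two copies of the map
\[
(a_r)\longmapsto\Big(\sum_ra_re^{-Y_r},\ \Big(\sum_ra_rY_r^{-l-3}\Big)_{l<J}\Big).
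\]
Choose $L$ so large that the $J$th derivative of $Y^{J+2}e^{-Y}$ has no zero in $(0,Y_1]$. By Rolle's theorem, no nontrivial combination of this function and a polynomial of degree less than $J$ vanishes at all $J+1$ points $Y_r$. The limiting map is therefore invertible.

For large $n$ we can thus satisfy \eqref{rad} and prescribe the singular parts, with uniform bounds. Lemma \ref{division} then gives $y$ and $\psi$, also with uniform bounds. The harmonics $\pm n$ of the regular parts are
\[
\lesssim\sum_{|n_j|=n}|q_j|+|\psi_n|_0+n|y_n|_0\lesssim n^{-1}\Big(\sum_{|n_j|=n}|a_j|+\|F\|\Big).
\]
After weighting, they form an error of operator norm $O(k_n^{-1/2})$. A Neumann series gives right inverses that are uniformly bounded for $n\ge n_0$. We take $n_0$ larger than all harmonics of $\eta_*$.

\emph{Low harmonics.} Fix $1\le n<n_0$. Each choice of position below can avoid any given countable set, so all antennas can be kept distinct. Since only finitely many are added, \eqref{sep} persists.

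First install two antennas of frequency $n$ at different positions. By \eqref{An}, their amplitudes can be used to prescribe $\mathcal A_n(k_n)$ and $\mathcal A_n(-k_n)$. So \eqref{rad} can always be met.

When $F=0$ and $\mathcal A_n(\pm k_n)=0$, \eqref{cramer} gives
\begin{equation}\label{response}
\hat y_n=-\frac{\pi nk^3\mathcal A_n}{2D_n\sinh hk},\qquad \hat\psi_n=\frac{\pi n^2k^2\mathcal A_n}{2D_n\sinh hk}.
\end{equation}
Fix $0<c<\delta_*/3$. For $\tau\in(c,2c)$, three antennas at $\tau$ and $\tau\pm c$ realize
\[
\mathcal A_n=e^{k(h-d-\tau)}(\cosh ck-\cosh ck_n).
\]
Then $\hat y_n=\Phi(k)e^{-\tau k}$, where $\Phi\not\equiv0$ is real and analytic, and the product decays exponentially. The span of these functions is dense in the real space $L^2(\jb k^{2m}dk)$, even if countably many $\tau$ are omitted. Indeed, if $f$ is orthogonal to them, then $\int f\Phi e^{-\tau k}\jb k^{2m}dk$ vanishes throughout the strip $c<\re\tau<2c$, and Fourier uniqueness gives $f=0$. The transform of the $n$th harmonic of $\eta_*$ is real. So finitely many antennas give a solution of the homogeneous surface equations whose $y_n$ is as close to this harmonic in $H^m(\R)$ as we wish.

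It remains to control the $T_l^{\lin}$. Add antennas at $\varrho,2\varrho,\dots,2J\varrho$, of which $J$ have frequency $n$ and $J$ have frequency $-n$. By Vandermonde's determinant, their contribution to the singular parts can be any $\mathbf t\in\R^{2J}$, with amplitudes $O(\varrho^3|\mathbf t|)$. Restore \eqref{rad} with the first two antennas. By \eqref{response}, the resulting changes of $y_n$ and $\psi_n$ are $O(\varrho^3|\mathbf t|)$ in $H^m(\R)$. By \eqref{ext}, so are the changes of the regular parts. For small $\varrho$ the total change of $(T_l^{\lin})$ is therefore an invertible function of $\mathbf t$.

This gives a bounded right inverse for the block. It also turns our approximation of $\eta_*$ into an element of the kernel, at the cost of an error $O(\varrho^3)$ in $H^m(\R)$. There are finitely many low blocks, so the proof is complete.
\end{proof}

\section{The ansatz and its estimates}\label{s5}

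\subsection{A stationary configuration}
Fix the antennas of Proposition \ref{linear}. For small $\lambda>0$, give each antenna $j$ a \emph{partner} $j'$ at
\[
\delta_{j'}=\delta_j-\ell_j\sgn(n_jR_0(0)),\qquad \ell_j=\lambda|n_j|^{-4}.
\]
Set $n_{j'}=n_j$, $\ell_{j'}=\ell_j$, $q_{j'}=0$ and $(j')'=j$. Let $\cD$ be the set of all antennas and partners. By \eqref{sep}, the discs $\Delta_j=\{|\zeta-\delta_j|<\ell_j/4\}$, $j\in\cD$, satisfy
\begin{equation}\label{discs}
\operatorname{dist}(\Delta_j,\Delta_k)\ge\tfrac12\max(\ell_j,\ell_k)\quad(j\ne k),\qquad
\sum_{k\ne j,j'}\frac{\ell_k}{|\delta_j-\delta_k|}\le C\lambda .
\end{equation}

Consider the flat strip with a configuration close to the core, together with a vortex of strength $\kappa_j=\ell_j\delta_j^Ju_j$ at each $\delta_j$, $j\in\cD$. Let $\ba$ consist of the $3J+2$ core parameters and $u\in\ell^\infty(\cD)$. Mark the fields of this configuration by the superscript $\st$, and let $V_j^\st$ be $V^\st$ with the pole of vortex $j$ removed. Define
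\[
\cM(\ba)=\Big(\big(V_k^\st(b_k)\big)_{|k|\le J},\ (T_l^\st)_{l<J},\ \big(\delta_j^{-J}(V_j^\st-\mathcal T^\st)(\delta_j)\big)_{j\in\cD}\Big)\in\R^{3J+1}\times\ell^\infty(\cD).
\]

\begin{lemma}\label{static}
For small $\lambda$ the analytic map $\cM$ has a zero $\ba^0$ at which $\cM'$ has a bounded right inverse. For $\ba$ near $\ba^0$ we have $|\kappa_j|\eqsim|n_j|^{-44}$ and $|V_j^\st-\mathcal T^\st|\lesssim\delta_j^J$ on $\Delta_j$. Moreover $\kappa_j/n_j>0$ for every antenna $j$.
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{taylor}
\frac1{\zeta-z}+\sum_{l<J}\frac{\zeta^l}{z^{l+1}}=\frac{(\zeta/z)^J}{\zeta-z}.
\end{equation}
The sum of $H^\st$ and the poles of the core is holomorphic on $|\zeta|<3\delta_*$. Write its Taylor remainder of order $J$ as $\zeta^JR(\zeta;\ba)$. Then
\[
(V_j^\st-\mathcal T^\st)(\zeta)=\zeta^J\Big(R(\zeta;\ba)+\sum_{k\in\cD\setminus\{j\}}\frac{\ell_ku_k}{\zeta-\delta_k}\Big)+\kappa_j\sum_{l<J}\frac{\zeta^l}{\delta_j^{l+1}} .
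\]
By \eqref{discs} this is $O(\delta_j^J)$ on $\Delta_j$, and the $j$th component of $\cM$ is
\[
R(\delta_j;\ba)+\sgn(\delta_j-\delta_{j'})u_{j'}+O(\lambda|u|_{\ell^\infty}).
\]
The vortices of $\cD$ change $R$ and the first $3J+1$ components by $O(\lambda|u|_{\ell^\infty})$. These bounds also hold for complex $\ba$. So as $\lambda\to0$, the map $\cM$ and its derivative converge locally uniformly to those of a triangular system. This system consists of the equations of Lemma \ref{core} and equations that determine each $u_{j'}$. At its solution, $|u_j|$ and $|u_{j'}|$ equal $|R_0(\delta_j)|$ for each antenna $j$, and $u_j$ has the sign of $n_j$. The implicit function theorem, applied on a complement of the one-dimensional kernel, finishes the proof.
\end{proof}

From now on $\lambda$ is fixed. By \eqref{Pbound}, $\vartheta^\st(\ba)\in\cH^{3/2}$ depends analytically on $\ba$. Put
\[
\eta_0=-\tfrac12(g-\sigma\p_\alpha^2)^{-1}\big(\vartheta^\st(\ba^0)^2\big)\in\cH^3 .
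\]
This function is negative on $\R$, because the Green function is positive and $\vartheta^\st(\ba^0)$, having poles, is not identically zero.

\subsection{The ansatz}
We set
\begin{equation}\label{ansatz}
y=\ep^4\eta_0+\ep^5\tilde y,\qquad \psi=\ep^5\tilde\psi,\qquad \ba=\ba^0+\ep^2\tilde\ba .
\end{equation}
Each vortex of the stationary configuration is replaced by a \emph{group} with total strength $\ep^2\kappa_j$ and center of vorticity
\[
c_k=b_k+\ep^4\xi_k\quad\text{(core)},\qquad c_j=\delta_j+\ep^4\delta_j^J\xi_j\quad(j\in\cD).
\]
The $\xi$ are $2\pi$-periodic with zero mean. Core vortices and partners remain single vortices. An antenna becomes a group of three: a \emph{host} of strength $\ep^2\kappa_j-2\gamma_j$, and two \emph{satellites} of strength $\gamma_j$. The positions of the satellites relative to the host are
\begin{equation}\label{sat}
\rho_j^\pm=\pm r_j\exp\big(\tfrac i2n_jt+\ep^{1/2}|n_j|^{-20}\chi_j^\pm\big),\qquad
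r_j^2=\frac{2\ep^2\kappa_j}{n_j},\qquad \gamma_j=\frac{\ep^5q_j}{2r_j^2}.
\end{equation}
The host is thus at $c_j-\gamma_j(\rho_j^++\rho_j^-)/(\ep^2\kappa_j)$. We require $\chi_j^\pm(t+2\pi)=\chi_j^\pm(t)$ for even $n_j$, and $\chi_j^\pm(t+2\pi)=\chi_j^\mp(t)$ for odd $n_j$. In the second case the satellites change places after one period. In both cases the measure $\nu_j=\sum\Gamma_a\delta_{\zeta_a}$ of the group is $2\pi$-periodic. Reversibility is imposed by
\[
\overline{\xi_k(t)}=\xi_{-k}(-t)\ \text{(core)},\qquad \overline{\xi_j(t)}=\xi_j(-t)\ (j\in\cD),\qquad \overline{\chi_j^\pm(t)}=\chi_j^\pm(-t).
\]

For $j\in\cD$ we use two Banach algebras of functions $u=\sum_{n\in\Z/2}u_ne^{int}$, with norms
\[
|u|_{B_j}=\sum_n\jb n^{S-60}\jb{n/n_j}^{60}|u_n|,\qquad |u|_{C_j}=\sum_n\jb{n/n_j}^{S}|u_n| .
\]
We have $|e^{in_jt/2}|_{C_j}\lesssim1$. Comparing weights gives, for $S-60\le s\le S$,
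\begin{equation}\label{weights}
|u|_{C_j}\le|u|_{B_j}\le|u|_{A^S},\qquad |u|_{B_j}\le|n_j|^{S-60}|u|_{C_j},\qquad |u|_{A^s}\le|n_j|^{s-S+60}|u|_{B_j}.
\end{equation}
The unknown is $\bu=(\tilde y,\tilde\psi,q,\tilde\ba,\xi,\chi)$, where $\tilde y$ and $\tilde\psi$ may have nonzero time means. Its norm is
\[
|\tilde y|_{\cX^3}+|\Lambda\tilde\psi|_{\cX^{3/2}}+|q|+|\tilde\ba|+\max_{\rm core}|\xi_k|_{A^S}+\sup_{j\in\cD}|\xi_j|_{B_j}+\sup_{j,\pm}|\chi_j^\pm|_{C_j}.
\]

All estimates below are uniform for $\bu$ in any fixed ball and $\ep$ small. They use only bounded linear maps and convergent power series in Banach algebras. They therefore hold on the complexification of this real Banach space, where each conjugated quantity is read as the reflected quantity to which it is equal by reversibility. With this convention, \emph{every remainder is a holomorphic function of $\bu$}.

\subsection{Estimating the nonlinearity}
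For $f=f(z,t)$ write $\nu_j(f)=\sum\Gamma_af(\zeta_a(t),t)$, summed over group $j$.

\begin{lemma}\label{moments}
Let $j\in\cD$ and $n=|n_j|$. If $f:\Delta_j\to B_j$ is holomorphic with $\sup|f|_{B_j}\le1$, then
\[
\nu_j(f)=\ep^2\kappa_jf(\delta_j)+\tfrac12\ep^5q_je^{in_jt}f''(\delta_j)+\mathfrak r .
\]
The middle term is $O(\ep^5n^{-52})$ in $B_j$, and
\[
|\mathfrak r|_{B_j}\lesssim\ep^{11/2}n^{-70},\qquad |\mathfrak r|_{A^s}\lesssim\ep^{11/2}n^{s-S-10}\quad(S-60\le s\le S).
\]
The same holds if the Fourier coefficients of $f$ lie in a Banach space. It also holds for the conjugate configuration, with $e^{-in_jt}$ in place of $e^{in_jt}$.
\end{lemma}

\begin{proof}
The relevant sizes are
\begin{equation}\label{sizes}
\delta_j^J\eqsim n^{-40},\quad \ell_j\eqsim n^{-4},\quad |r_j|\eqsim\ep n^{-45/2},\quad |q_j|\lesssim n^{-S},\quad \Big|\frac{\gamma_j}{\ep^2\kappa_j}\Big|\lesssim\ep n^{89-S}.
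\end{equation}
By Cauchy's estimates, each derivative of $f$ costs a factor $n^4$. With \eqref{weights}, this bounds the middle term. It also gives
\[
\ep^2|\kappa_j|\,|f(c_j)-f(\delta_j)|_{B_j}\lesssim\ep^6n^{-44-40+4},
\]
which proves the lemma for partners.

For an antenna, expand $f$ about $c_j$ in the algebra $C_j$. Let $m_p=\nu_j((z-c_j)^p)$. Then $m_0=\ep^2\kappa_j$, $m_1=0$, and
\[
m_2=\gamma_j\big((\rho_j^+)^2+(\rho_j^-)^2\big)-\frac{\gamma_j^2}{\ep^2\kappa_j}(\rho_j^++\rho_j^-)^2
=\ep^5q_je^{in_jt}\big(1+O(\ep^{1/2}n^{-20})\big).
\]
For $p\ge3$ we have $|m_p|_{C_j}\le\ep^5|q_j|C^p|r_j|^{p-2}$. There are three errors: the correction to $m_2$, the replacement of $f''(c_j)$ by $f''(\delta_j)$, and the terms with $p\ge3$. Their sum in $C_j$ is
\[
\lesssim\ep^5n^{-S}\big(\ep^{1/2}n^{-20+8}+\ep^4n^{-40+12}+\ep n^{-45/2+12}\big)\lesssim\ep^{11/2}n^{-S-10}.
\]
Now apply \eqref{weights}.
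\end{proof}

Below, quantities marked $\st$ are evaluated at $\ba$, and those marked $\lin$ at $(\tilde y,\tilde\psi,q)$.

\begin{lemma}\label{expand}
We have
\begin{align*}
\vartheta&=\ep^2\vartheta^\st+\ep^5\vartheta^\lin+O(\ep^{11/2})&&\text{in }\cX^{3/2},\\
H(\zeta)&=\ep^2H^\st(\zeta)+\ep^5H^\lin(\zeta)+O(\ep^{11/2})&&\text{in }A^S,\text{ uniformly for }|\zeta|\le d/4,\\
T_l&=\ep^2T_l^\st+\ep^5T_l^\lin+O(\ep^{11/2})&&\text{in }A^{S_l},\\
\mathcal N&=\tfrac12\ep^4\vartheta^\st(\ba^0)^2+O(\ep^6)&&\text{in }\cX^1.
\end{align*}
Also $y_\alpha X_t-y_tX_\alpha=O(\ep^9)$ in $\cX^{3/2}$, and $[yX_t]=O(\ep^9)$ in $\cH^3$.
\end{lemma}

\begin{proof}
By \eqref{ext}, the function $\theta\mapsto\cE y(-id-i\theta)$ is holomorphic on $|\theta|<3d/4$ with values in $A^S$, and it is $O(\ep^4)$ there. The contraction principle in $A^S$ gives $\Theta(\zeta)=\zeta(1+O(\ep^4))$ for $|\zeta|<2d/3$. Hence $K-K_0$ and $K^*-K_0^*$ are $O(\ep^4)$ in $A^S$. Taylor expansion and \eqref{Pbound} give
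\begin{equation}\label{Pdiff}
|P(\cdot,\Theta(z))-P(\cdot,z)|_{A^S(\cH^s)}\lesssim\ep^4|z|^{-s-1/2},\qquad s=0,\tfrac32,
\end{equation}
both near the core and on the discs $|z-\delta_j|<\delta_j/2$. In each of the first three formulas, a core vortex therefore contributes its stationary value up to $O(\ep^6)$.

For $\vartheta$, apply Lemma \ref{moments} to $f(z)=P(\cdot,\Theta(z))$, which has size $\delta_j^{-2}$ in $A^S(\cH^{3/2})$. The remainders sum to $O(\ep^{11/2}\sum|n_j|^{-10+4/3})$. By \eqref{Pdiff}, replacing $\Theta$ by the identity changes the sum of the monopole terms by $O(\ep^6)$. It changes the $j$th quadrupole term in $\cX^{3/2}$ by
\[
\lesssim\ep^9|q_j|\big(|n_j|^{S-1}\delta_j^{-4}+|n_j|^S\delta_j^{-5/2}\big)\lesssim\ep^9|q_j||n_j|^{S+5/3},
\]
which is summable. The conjugate terms are treated in the same way.

The formula for $H$ follows from Lemma \ref{moments} applied to the bounded kernels $K$ and $K^*$, together with $\tilde\psi,\tilde y_t\in A^S(\cH^0)$. For $T_l$, apply the lemma to $f=z^{-l-1}$. The $j$th remainder in $A^{S_l}$ is
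\[
\lesssim\ep^{11/2}|n_j|^{S_l-S-10}\delta_j^{-l-1}\eqsim\ep^{11/2}|n_j|^{-10+1/3},
\]
which is again summable.

On the surface we now have $W=\ep^2\vartheta^\st(\ba^0)+O(\ep^4)$ in $\cX^{3/2}$ and $Z'=1+O(\ep^4)$ in $\cX^2$. By \eqref{X}, multiplication by $Z_t$ has norm $O(\ep^5)$ on $\cX^1$ and $\cX^{3/2}$. The algebra property gives the bounds for $\mathcal N$ and for $y_\alpha X_t-y_tX_\alpha$. Finally, \eqref{X} gives $|[yX_t]|_3\lesssim\sum|n|\,|y_n|_3|y_{-n}|_3$.
\end{proof}

Let $V_j$ be $V$ with the poles of group $j$ removed. For $j\in\cD$ define the \emph{modified field}
\[
\widetilde V_j=V_j-\Pi_j\mathcal T,
\]
where $\Pi_j$ is the projection onto the harmonics $|n|\le|n_j|$. It equals $V_j$ once $\mathcal T=0$. Its advantage is that it is small for every $\bu$.

\begin{lemma}\label{local}
Uniformly for $j\in\cD$ and $\zeta\in\Delta_j$,
\[
\widetilde V_j(\zeta)=\ep^2(V_j^\st-\mathcal T^\st)(\zeta)+O(\ep^5\delta_j^J)\qquad\text{in }B_j .
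\]
Near a core vortex $b_k$ we have $V_k=\ep^2V_k^\st+O(\ep^5)$ in $A^S$.
\end{lemma}

\begin{proof}
The last statement follows from Lemmas \ref{moments} and \ref{expand}, since the other groups are at a fixed distance from $b_k$. For the first, put $\check V=V_j-\ep^2V_j^\st$ and $\check{\mathcal T}=\mathcal T-\ep^2\mathcal T^\st$. Splitting the harmonics at $|n_j|$ gives
\begin{equation}\label{split}
|\check V-\Pi_j\check{\mathcal T}|_{B_j}\lesssim|\check V-\check{\mathcal T}|_{A^{S-60}}+|n_j|^{-60}|\check V|_{A^S}.
\end{equation}
The contribution of $H$ and the core to $\check V$ is holomorphic on $|\zeta|<3\delta_*$ and is $O(\ep^5)$ in $A^S$. Its Taylor remainder on $\Delta_j$ is therefore $O(\ep^5\delta_j^J)$.

To bound the rest of $\check V$, apply Lemma \ref{moments} to each group $k\in\cD\setminus\{j\}$ with $f(z)=(\zeta-z)^{-1}$. Since $|\zeta-z|\ge\ell_j/2$, we get
\[
|\check V|_{A^S}\lesssim\ep^5+\ep^5\ell_j^{-3}\sum_k\big(|q_k||n_k|^S+|n_k|^{-10}\big)\lesssim\ep^5|n_j|^{12}.
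\]
The last term in \eqref{split} is thus $O(\ep^5|n_j|^{-48})$, which suffices.

By \eqref{taylor}, a group $k\in\cD\setminus\{j\}$ contributes $\nu_k(f)$ to $V_j-\mathcal T$, with $f(z)=(\zeta/z)^J/(\zeta-z)$. The group $k=j$ contributes $\nu_j(f)$ with $f(z)=\sum_{l<J}\zeta^lz^{-l-1}$. In both cases, by \eqref{discs},
\[
\sup_{\Delta_k}|f|\lesssim\delta_j^J\delta_k^{-J}\ell_k^{-1}\lesssim\delta_j^J|n_k|^{44}.
\]
By Lemma \ref{moments}, these groups contribute $O(\ep^5\delta_j^J\sum_k|n_k|^{44-52})$ to $|\check V-\check{\mathcal T}|_{A^{S-60}}$. The sum converges.
\end{proof}

\section{Proof of the main result}\label{s6}

\subsection{The fixed point problem}
We solve the oscillating part of \eqref{surf}, the mean equations \eqref{mean}, the conditions $T_l=0$, and the vortex equations \eqref{HK2} with $V_j$ replaced by $\widetilde V_j$ for $j\in\cD$. Since $\mathcal T=0$ is among these equations, any solution satisfies \eqref{surf} and \eqref{HK2} in their original form. All of the equations respect the symmetry and periodicity conditions imposed on $\bu$.

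\emph{The surface.} Divide the oscillating parts of \eqref{surf} and of $T_l=0$ by $\ep^5$. By Lemma \ref{expand} they become
\begin{equation}\label{F1}
\cL(\tilde y^\circ,\tilde\psi^\circ,q)=O(\ep^{1/2})
\end{equation}
in the target space of $\cL$. By the same lemma and the definition of $\eta_0$, \eqref{mean} becomes
\begin{equation}\label{F2}
[\tilde y]=O(\ep),\qquad[\tilde\psi]=O(\ep)\qquad\text{in }\cH^3 .
\end{equation}

\emph{The centers.} Interactions within a group do not move its center of vorticity. For $j\in\cD$, Lemmas \ref{static} and \ref{local} give
\begin{equation}\label{small}
\sup_{\Delta_j}|\widetilde V_j|_{B_j}\lesssim\ep^2\delta_j^J .
\end{equation}
Since $|\kappa_j|^{-1}|n_j|^{-52}\lesssim1$, Lemmas \ref{moments} and \ref{local} show that the equation for the center is
\[
i\,\overline{\dot c_j}=\frac{\nu_j(\widetilde V_j)}{\ep^2\kappa_j}=\ep^2(V_j^\st-\mathcal T^\st)(\delta_j)+O(\ep^5\delta_j^J)\qquad\text{in }B_j .
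\]
For the core it is $i\overline{\dot c_k}=\ep^2V_k^\st(b_k)+O(\ep^5)$ in $A^S$. Integrating the oscillating parts in time gives
\begin{equation}\label{F3}
\xi=O(\ep).
\end{equation}
The means of these equations, together with $[T_l]=0$, read $\cM(\ba^0+\ep^2\tilde\ba)=O(\ep^3)$. That is,
\begin{equation}\label{F4}
\cM'(\ba^0)\tilde\ba=O(\ep).
\end{equation}

\emph{The satellites.} Fix an antenna, drop the index $j$, and let $\zeta_0$ be the position of its host. The total strength is nonzero. So the three equations of motion are equivalent to the equation for the center together with the two relative equations
\[
i\,\overline{\dot\rho^\pm}=\frac{\ep^2\kappa}{\rho^\pm}+\gamma\Big(\frac1{\rho^\pm-\rho^\mp}+\frac1{\rho^\mp}-\frac1{\rho^\pm}\Big)+\widetilde V(\zeta_0+\rho^\pm)-\widetilde V(\zeta_0).
\]
Put $\phi=\ep^{1/2}|n|^{-20}\chi^\pm$, divide by $\overline{\rho^\pm}$, and use $\ep^2\kappa/r^2=n/2$. In the algebra $C_j$ we obtain
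\[
i\,\overline{\dot\phi}+\frac n2(\phi+\bar\phi)=\frac n2\big(e^{-\phi-\bar\phi}-1+\phi+\bar\phi\big)+O\Big(\frac{n\gamma}{\ep^2\kappa}\Big)
+\frac{\rho^\pm}{\overline{\rho^\pm}}\int_0^1\widetilde V'(\zeta_0+\tau\rho^\pm)\,d\tau .
\]
By \eqref{sizes} and \eqref{small}, the right side $F$ satisfies
\[
|F|_{C_j}\lesssim\ep|n|^{-39}+\ep|n|^{90-S}+\ep^2|n|^{-36}\lesssim\ep|n|^{-36}.
\]
With $\phi=\phi_1+i\phi_2$, the left side is $\dot\phi_2+n\phi_1+i\dot\phi_1$. By reversibility, $\re F$ is even in $t$ and $\im F$ is odd. The unique reversible solution of the linear equation is
\[
\phi_1=\p_t^{-1}\im F+[F]/n,\qquad \phi_2=\p_t^{-1}(\re F-n\phi_1),
\]
where $\p_t^{-1}$ is the primitive with zero mean. This solution operator has norm $O(|n|)$ on $C_j$ and commutes with the shift by $2\pi$. The satellite equations therefore take the form
\begin{equation}\label{F5}
\chi=O(\ep^{1/2}).
\end{equation}

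\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Equations \eqref{F1}, \eqref{F2}, \eqref{F3}, \eqref{F4} and \eqref{F5} have the form $\mathbf L\bu=\mathbf R_\ep(\bu)$. The bounded linear operator $\mathbf L$ does not depend on $\ep$. By Proposition \ref{linear} and Lemma \ref{static} it has a bounded right inverse $\mathbf G$, and its kernel contains $\bu_1=(\eta_1,\psi_1,q^1,0,0,0)$.

The remainder $\mathbf R_\ep$ is holomorphic and $O(\ep^{1/2})$ on the complex ball of radius $2$ about $\bu_1$. By Cauchy's estimate, its Lipschitz constant on the ball of radius $1$ is also $O(\ep^{1/2})$. For small $\ep$, the map
\[
\bu\longmapsto\bu_1+\mathbf G\mathbf R_\ep(\bu)
\]
is thus a contraction of the real closed unit ball about $\bu_1$. Its fixed point satisfies $\bu=\bu_1+O(\ep^{1/2})$ and solves all of our equations.

It remains to check the stated properties. Since $Z'=1+O(\ep^4)$ on the closed strip, $Z$ is conformal and the surface is the analytic graph of $\eta=y\circ(\mathrm{id}+X)^{-1}$. By \eqref{PW}, the norm of $\cH^0$ controls every Sobolev norm on $\R$. With \eqref{X}, this gives $\eta=y+O(\ep^8)$ in $Y$. Then \eqref{asym} follows from \eqref{ansatz}, Lemma \ref{static} and \eqref{sizes}. Exponential decay at any rate $\mu_0<\mu$ follows from the definition of $\cH^s$, a shift of contour in \eqref{ext}, and the formula for $W$.

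Discard any satellites of zero strength. Each group $j\in\cD$ stays in its own disc $\Delta_j$, and its vortices are at mutual distances $\eqsim r_j$. So the vortices are distinct and accumulate only at $z_*(t)$. Their speeds are uniformly bounded, by \eqref{small} and the boundedness of $n_jr_j$. In the double sum in \eqref{HK}, pairs within an antenna contribute $\lesssim\sum_j|\kappa_j\gamma_j|/r_j$, and pairs from different groups of $\cD$ contribute $\lesssim\sum_{j,k}|\kappa_j\kappa_k|/\ell_k$. Both sums are finite, as is the contribution of the core. The flow is therefore a wave with point vortices. It is periodic because $y$, $\psi$ and all the measures $\nu_j$ are.
\end{proof}

\end{document}
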